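# Envy-Free Cake Cutting with Nearly Cubic Query Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized protocol that divides a whole cake among $n$ agents with no envy, using $O(n^3\log^2 n)$ Robertson–Webb queries in expectation. Its output is always correct. The best previous bounds were $\tilde O(n^5)$ for randomized protocols and $O(n^6\log n)$ for deterministic ones. The known lower bound is $\Omega(n^2)$. Our bound also holds for chores, and for redividing a nearly envy-free allocation so that no owner loses value.

## 1. Introduction

The cake is $[0,1)$. Agent $i$ has a finite nonatomic Borel measure $v_i$, and a *piece* is a finite union of half-open intervals. An allocation $(X_1,\dots,X_n)$ is *envy-free* if $v_i(X_i)\ge v_i(X_j)$ for all $i,j$. For *chores* the inequality is reversed. An allocation is *complete* if its pieces partition the cake.

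In the Robertson–Webb model [12], an evaluation query returns $v_i([x,y))$. A cut query returns the smallest $y\ge x$ for which $v_i([x,y))$ has a prescribed value. Like the earlier randomized protocols [7, 10], ours uses exact real arithmetic and uniform real random numbers. The valuations are fixed and arbitrary.

### Previous results

Brams and Taylor [6] gave a finite but unbounded protocol. The main query bounds for complete, exactly envy-free division are as follows.

| Source | Type | Cake | Chores |
|---|---|---|---|
| Aziz–Mackenzie 2016 [3] | deterministic | tower of six $n$'s | |
| Ye–Bai 2026 [15] | deterministic | $n^{O(1)}2^n$ | |
| Mackenzie–Suzuki 2026 [10] | randomized | $\tilde O(n^{30})$ | |
| Farhadi–Hajiaghayi 2026 [7] | randomized | $O(n^{12}\log n)$ | $O(n^{12}\log n)$ |
| Aziz 2026 [2] | deterministic | $O(n^6\log n)$ | $O(n^7\log n)$ |
| Mackenzie–Suzuki, November 2026 note, as reported in [2] | randomized | $\tilde O(n^5)$ | |
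| **This paper** | randomized | $O(n^3\log^2 n)$ | $O(n^3\log^2 n)$ |

Procaccia [11] proved an $\Omega(n^2)$ lower bound, and Farhadi and Hajiaghayi [7] proved one for randomized protocols.

### New results

**Theorem 1.** There is a randomized protocol that, for any $n\ge2$ valuations, terminates almost surely and returns a complete, exactly envy-free allocation consisting of $O(n^2\log^2 n)$ intervals. It uses $O(n^3\log^2 n)$ queries, both in expectation and with probability at least $1-e^{-n}$. The same holds for chores.

This reduces the gap between the upper and lower bounds from $\tilde O(n^3)$ to $\tilde O(n)$. We do not close that gap, and we do not improve the deterministic bound.

Theorem 1 follows from a statement about redivision. Segal-Halevi [13] studied how to redivide a cake while protecting its current owners, and asked when this is compatible with envy-freeness.

**Theorem 2.** Let $B_1,\dots,B_n$ be an existing partial allocation with unallocated part $R$. Suppose that $v_i([0,x))$ is known for every agent $i$ and every endpoint $x$ of these pieces, and that
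$$v_i(R)>0,\qquad v_i(B_j)-v_i(B_i)\le \frac{v_i(R)}{2n^2}\qquad\text{for all } i,j .$$
Then, within the query bounds of Theorem 1, one can find a complete envy-free allocation $X$ in which no $B_j$ is cut and $v_i(X_i)\ge v_i(B_i)$ for every $i$.

### Method and credit

If all agents valued the unallocated cake alike, it would act as money, and the subsidies of Halpern and Shah [8] would remove all envy. Mackenzie and Suzuki [10] pay such subsidies with cake cut at random positions, and we follow them in this. Two ingredients are new.

1. **A linearity test for cake (Section 4).** We measure how much the values of random arcs of *one* random length fluctuate. An argument in the style of Blum–Luby–Rubinfeld [5] and Hyers [9] shows that random arcs of *every* small length act as money, up to an error of the order of that fluctuation. If the fluctuation is zero, we finish exactly. Otherwise we pass to a remainder of comparable size and use the fluctuating arcs to separate the agents into two groups. This costs $O(n^2\log n)$ queries, however small the fluctuation is.

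2. **Rounding that pays for itself (Section 3).** Turning a fractional division into real pieces is expensive only when many agents disagree. In that case we split the agents into many independent groups. Each group created costs $O(n^2\log^2n)$ queries, and only $O(n)$ groups are ever created.

Our rounding step adapts that of Alon and Graur [1], with the weighted-median cut used by Aziz [2]. Groups are protected from one another by irrevocable advantages [3, 6]. The principle that disagreement yields strict advantages underlies super envy-free division [4].

## 2. Preliminaries

Put $N=Cn$, where $C$ is a sufficiently large absolute constant. We work with groups of $k\le n$ agents, renumbered $1,\dots,k$. Thus any fixed multiple of $k$ is at most $N$.

A point $x$ is *recorded* if $v_i([0,x))$ is known for every agent in the group. Recording a point costs $k$ queries. A piece is recorded if its endpoints are. Reading a recorded piece from left to right, an agent can mark or evaluate a prefix of it with $O(1)$ queries.

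A **task** consists of a group, a *bundle* $B_i$ for each member, and a *pool* $R$. These pieces are disjoint and recorded, and $v_i(R)>0$ for each member. Within a task we normalize $v_i(R)=1$. The task is **ready** if $v_i(B_j)\le v_i(B_i)+N^{-9}$ for all $i,j$.

A **solution** permutes the bundles and distributes the whole pool so that the result is envy-free within the group. In a solution, agent $i$ receives value at least $v_i(B_i)$, since she does not envy the holder of $B_i$.

### Items and money

Let $w_{ip}$ be the value of item $p$ to agent $i$, for $k$ agents and $k$ items. An **equilibrium** is a bijection $\pi$ from agents to items, together with real payments $y_p$, such that
$$t_i:=w_{i\pi(i)}+y_{\pi(i)}=\max_p\,(w_{ip}+y_p)\qquad\text{for all } i .$$
We call $t_i$ the utility of $i$, and put
$$\operatorname{slack}(i,j)=t_i-w_{i\pi(j)}-y_{\pi(j)}\ge0 .$$
The equilibrium has **gap** $\gamma$ if the agents can be partitioned into two nonempty sides so that $\operatorname{slack}(i,j)\ge\gamma$ whenever $i,j$ are on opposite sides.

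Adding a constant to all payments changes no slack. The formula for $t_i$ also gives
$$\min_p\,(w_{ip}-w_{1p})\le t_i-t_1\le\max_p\,(w_{ip}-w_{1p}).\tag{1}$$

The first lemma is the subsidy construction of [8].

**Lemma 3.** Suppose $w_{ij}\le w_{ii}+e$ for all $i,j$. Then there is an equilibrium with payments in $[0,ke]$. Suppose also that $w_{ij}\le w_{ii}-\gamma$ for all $i,j$ on opposite sides of some partition into two nonempty sets, where $\gamma>ke$. Then this equilibrium has gap $\gamma-ke$.

*Proof.* Subtract $w_{ii}$ from row $i$, so that all entries are at most $e$. Let $\pi$ be a maximum-weight assignment. Its weight is nonnegative.

Give the arc $i\to j$ weight $w_{i\pi(j)}-w_{i\pi(i)}$. By the choice of $\pi$, no cycle has positive weight. Let $y_{\pi(i)}$ be the largest weight of a possibly empty path starting at $i$. These payments are nonnegative and form an equilibrium. A simple path whose set of arc tails is $S$ has weight at most
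$$|S|e-\sum_{i\in S}w_{i\pi(i)}\le |S|e+\sum_{i\notin S}w_{i\pi(i)}\le ke .$$

For the second claim, $t_i\ge w_{ii}=0$. Any item from the opposite side is worth at most $ke-\gamma<0$ to $i$, including its payment. So every agent receives an item from her own side, and the claimed gap follows. ∎

In particular, every square matrix has an equilibrium. The next lemma is in the spirit of the lattice property of assignment markets [14].

**Lemma 4.** Take two equilibria for the same agents on disjoint sets of items, with utilities $t$ and $t'$. Put $z_i=t_i-t_i'$, and suppose $|z_r-z_1|\ge\Gamma>0$ for some agent $r$. Then there is $\theta$ with $|\theta-z_1|\le\Gamma$ and the following property. If $\theta$ is added to all payments of the second equilibrium, and each agent keeps the better of her two items with its payment, the result is an equilibrium with gap $\Gamma/(2k)$.

*Proof.* Consider the interval of length $\Gamma$ that starts at $z_1$ and extends towards $z_r$. The numbers $z_i$ cut it into at most $k$ parts. Let $\theta$ be the midpoint of a longest part. Then $|z_i-\theta|\ge\Gamma/(2k)$ for all $i$, and $\theta$ separates $z_1$ from $z_r$.

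Agent $i$ obtains $\max(t_i,t_i'+\theta)$. Including payments, she values every item of the first equilibrium at most $t_i$, and every item of the second at most $t_i'+\theta$. So the result is an equilibrium, and the sides $\{z_i>\theta\}$ and $\{z_i<\theta\}$ give the gap. ∎

**Lemma 5.** Let $w$ be a $k\times 2k$ matrix whose first row is zero, and let $\Lambda>0$. One can find $k$ columns and an equilibrium on them such that either

- (a) $|t_i-t_1|>\Lambda$ for some $i$, or
- (b) $w_{i\pi(j)}\le w_{i\pi(i)}+2\Lambda$ for all $i,j$.

*Proof.* Add $k$ dummy agents with zero rows, and take an equilibrium with $t_1=0$. The dummies also have utility zero, so their items carry payment zero. If some real agent has $|t_i|>\Lambda$, restrict to the real agents and their items. This gives (a).

Otherwise the dummies' items satisfy $w_{ip}\le t_i\le\Lambda$. Take a new equilibrium of the real agents on these $k$ items, again with $t_1=0$. Agent 1 forces all payments to be at most $0$. If (a) fails for the new equilibrium, then
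$$y_{\pi(i)}=t_i-w_{i\pi(i)}\ge-2\Lambda .$$
So the payments differ by at most $2\Lambda$, which gives (b). ∎

## 3. Splitting a task

An **ideal solution** of a task is an equilibrium for the matrix $v_i(B_p)$ whose payments $m_p$ sum to $1$ and are all at least $1/(2k)$. It would be a solution if we could hand out the fraction $m_p$ of the pool in everybody's measure.

An equilibrium whose payments lie in an interval of length $1/(2k)$ becomes an ideal solution after a shift. By Lemma 3, ready tasks and the task of Theorem 2 have ideal solutions.

Fix an ideal solution, and relabel the bundles so that $i$ holds $B_i$. The recorded points cut $R$ into intervals, called *cells*. Define
$$d(i,j)=\sum_{\text{cells } I}|v_i(I)-v_j(I)|,$$
$$\delta(i,j)=d(i,j)+\min\{\operatorname{slack}(i,j),\operatorname{slack}(j,i)\}.$$
The **$\tau$-clusters** are the components of the graph that joins $i$ and $j$ when $\delta(i,j)\le\tau$. Their number is $\kappa(\tau)$. These notions always refer to the points recorded so far. By the triangle inequality,
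$$d(i,j)\le k\tau\quad\text{whenever $i,j$ lie in the same $\tau$-cluster.}\tag{2}$$

For a function $f$ on cells, write $v_i(f)=\sum_I f(I)v_i(I)$. A *fractional division* is a family of nonnegative functions $x_1,\dots,x_q$ that sum to $1$ on each cell. A cell is *shared* if at least two of the functions are positive on it.

**Lemma 6.** Let $x_1,\dots,x_q$ be a fractional division, let $1\le q,K\le 2k$, and let $0<\tau<1$. Put $J=\lceil\log_{4/3}(8k^3/\tau)\rceil$. With $O(k^2KJ)$ queries and $O(kKJ)$ new recorded points, we can either reach $\kappa(\tau)>K$, or partition $R$ into recorded pieces $Q_1,\dots,Q_q$ with
$$|v_i(Q_p)-v_i(x_p)|\le (kJ+1)\tau\qquad\text{for all } i,p.$$

*Proof.* Perform $J$ rounds, stopping if $\kappa(\tau)>K$. Each round has two steps.

*Sparsify.* Choose one representative from each current $\tau$-cluster. Consider the fractional divisions whose support lies within the current support and which preserve every representative's value of every part. They form a nonempty polytope. A vertex has at most $(\text{number of cells})+qK$ nonzero entries, and hence at most $qK$ shared cells. Move to a vertex. Each entry changes by at most $1$, so by (2) each agent's value of each part changes by at most $k\tau$.

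*Bisect.* Put $\mu=\sum_i v_i$. In each shared cell $I$ with $\mu(I)>0$, ask every agent for her midpoint. Record a weighted median of these marks, using weights $v_i(I)$. Agents of total weight at least $\mu(I)/2$ have at least half their value of $I$ to the left of the median, and likewise to the right. So each side has $\mu$-measure at most $\frac34\mu(I)$. Both sides inherit the fractions of $I$, which changes no values.

A cell that is not shared never becomes shared. After $J$ rounds there are therefore at most $2qK\le 8k^2$ shared cells, each of $\mu$-measure at most $k(3/4)^J$. Their total measure is at most $\tau$. Assign them arbitrarily. Each round records at most $qK$ points, at $O(k)$ queries per point. ∎

**Proposition 7 (Split).** Given a task with an ideal solution, we can deterministically replace it by $g$ ready tasks whose groups partition its agents, such that any solutions of the new tasks together solve the given task. The number $g$ is at least the initial value of $\kappa(N^{-30})$. The cost is $O(gk^2\log^2N)$ queries and $O(gk\log^2 N)$ recorded points.

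*Proof.* Put $\tau_\ell=N^{-30\ell}$. We work through levels $\ell=1,2,\dots$. At the start of level $\ell$, let $G_1,\dots,G_g$ be the current $\tau_\ell$-clusters.

*Turning disagreement into advantage.* Define functions on the current cells by
$$\chi_{jl}(I)=\operatorname{sign}\bigl(v_j(I)-v_l(I)\bigr),\qquad f_j(I)=\sum_{l=1}^k\bigl(\chi_{jl}(I)-v_l(\chi_{jl})\bigr).$$
Then $|f_j|\le2k$. Since $v_i(R)=1$,
$$v_i(f_j)=\sum_l\bigl(v_i(\chi_{jl})-v_l(\chi_{jl})\bigr).$$
The $l$-th term is at most $d(i,l)$, with equality when $j=i$. The term $l=j$ is zero. Hence
$$v_i(f_i)-v_i(f_j)\ge d(i,j).\tag{3}$$

Let $\bar f$ be the average of the $f_j$, and put $\rho=\tau_\ell/N^3$. Set aside $g$ new pools, each consisting of the fraction $\rho$ of every cell. Give agent $j$ the fractional piece
$$x_j=m_j-\frac{g\rho}{k}+\frac{f_j-\bar f}{16k^2}.$$
Each of the last two terms has absolute value at most $1/(4k)$, so $x_j\ge 0$. Also $\sum_jx_j=1-g\rho$. We have thus defined a fractional division into $k+g\le2k$ parts. By (3),
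$$v_i(B_i)+v_i(x_i)-v_i(B_j)-v_i(x_j)\ \ge\ \operatorname{slack}(i,j)+\frac{d(i,j)}{16k^2}\ \ge\ \frac{\delta(i,j)}{N^2}.\tag{4}$$
This is always nonnegative. It is at least $N\rho$ when $i,j$ lie in different sets $G_s$.

*Rounding.* Apply Lemma 6 with $\tau=\tau_{\ell+1}$ and $K=2g$. If it stops with $\kappa(\tau_{\ell+1})>2g$, discard the fractional division, keep the recorded points, and go to level $\ell+1$.

Each time this happens, $g$ more than doubles. So there are at most $1+\log_2k$ levels, and $J=O(\log^2N)$ throughout. The sum of $g$ over all levels is at most twice its final value. This gives the stated costs.

At the last level we obtain real pieces, each with error at most
$$\varepsilon=N^2\tau_{\ell+1}=\rho N^{-25}$$
for every agent. Add agent $j$'s piece to $B_j$, obtaining $B_j'$, and give each group $G_s$ one of the new pools. Every agent values every new pool within $\varepsilon$ of $\rho$. By (4), the normalized envy in each new task is at most $2\varepsilon/(\rho-\varepsilon)\le N^{-9}$. So the new tasks are ready.

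Finally, if $i,j$ lie in different groups, then
$$v_i(B_i')-v_i(B_j')\ge N\rho-2\varepsilon\ge\rho+\varepsilon.\tag{5}$$
In any solutions of the new tasks, $i$ receives at least $v_i(B_i')$. An agent outside her group receives some such $B_j'$ and part of one pool. By (5), $i$ does not envy that agent. ∎

## 4. Finding a disagreement

To make progress, Proposition 7 needs two clusters at an inverse-polynomial threshold. The agents, however, may disagree by an arbitrarily small amount. The following proposition deals with this.

**Proposition 8 (Attempt).** Given a ready task with $k\ge2$, there is a randomized procedure that uses $O(k^2\log k)$ queries and records $O(k\log k)$ points. It either reports failure or returns one of the following:

1. a solution of the task;
2. a task for the same group, every solution of which solves the given task, together with an ideal solution for which $\kappa(N^{-30})\ge2$.

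It reports failure with probability at most $9/10$.

### 4.1 Random arcs

Put $c=N^{-7}$ and $\zeta=N^{-20}$. Agent 1 cuts $R$ into pieces $R_1,\dots,R_k$ with
$$v_1(R_p)=1/k-6c\qquad(p\ne1).$$
We record these pieces. Put $L=v_1(R_1)\ge1/k$.

For $0<u<L$, let $\varphi(u)$ be the leftmost point at which the prefix of $R_1$ has $v_1$-value $u$. Put $\varphi(0)=0$ and $\varphi(L)=1$. Identify $[u,u')\subseteq[0,L)$ with the piece $R_1\cap[\varphi(u),\varphi(u'))$.

In this way, an interval of length $m$ on the circle $\mathbb R/L\mathbb Z$ determines a piece, which we call an **arc of length $m$**. Its value to agent 1 is $m$. To *draw* an arc is to choose its starting position uniformly and independently of the past. This takes $O(1)$ queries.

Let $Z_m\in[0,1]^k$ be the vector of values of a random arc of length $m$. Splitting a random arc at a fixed offset leaves both parts uniformly positioned. So, whenever $m+m'\le 8c$, there is a coupling in which
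$$Z_{m+m'}=Z_m+Z_{m'}.\tag{6}$$

Put $\beta=1/(400k)$, and define
$$q_i^-(a)=\min\{z:\Pr[Z_{a,i}\le z]\ge\beta\},\qquad q_i^+(a)=\max\{z:\Pr[Z_{a,i}\ge z]\ge\beta\},$$
$$D(a)=\max_i\bigl(q_i^+(a)-q_i^-(a)\bigr).$$
Arc values are differences of monotone functions of their endpoints, so these quantities are measurable. Below, $\|\cdot\|$ is the maximum norm.

**Lemma 9 (Linearity).** Suppose that $D(a)\le\sigma$ for all $a\in(0,c)$ outside a set of measure at most $c/5$. Then there is a vector $s^*$ such that, for **every** $m\in[0,8c]$,
$$\Pr\bigl[\|Z_m-ms^*\|>320\sigma\bigr]\le0.16 .$$

*Proof.* Call $m$ *$(\epsilon,r)$-concentrated* if some ball of radius $r$ contains $Z_m$ with probability at least $1-\epsilon$. If $D(a)\le\sigma$, then $a$ is $(1/200,\sigma)$-concentrated, because $2k\beta=1/200$.

Let $m\le c/2$. Since $2c/5<c/2$, there is $a\in(0,c/2)$ with both $D(a)\le\sigma$ and $D(a+m)\le\sigma$. By (6), $m$ is $(1/100,2\sigma)$-concentrated. Splitting an arc into 16 equal parts now shows that every $m\le8c$ is $(0.16,32\sigma)$-concentrated. Let $\psi(m)$ be the centre of a corresponding ball.

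Since $3\cdot0.16<1$, the three vectors in (6) lie in their balls simultaneously with positive probability. Therefore
$$\|\psi(m+m')-\psi(m)-\psi(m')\|\le96\sigma .$$

Put $s^*=\psi(8c)/(8c)$ and $e(m)=\psi(m)-ms^*$. The function $e$ is bounded, satisfies the same inequality, and vanishes at $8c$. Let $M=\sup_m\|e(m)\|$. For $m\le4c$, comparison with $e(2m)$ gives
$$\|e(m)\|\le M/2+48\sigma .$$
For $m>4c$, we have $\|e(m)\|\le\|e(8c-m)\|+96\sigma$. Thus $M\le M/2+144\sigma$, so $M\le288\sigma$. Adding the radius $32\sigma$ proves the lemma. ∎

### 4.2 The procedure

Two rules apply throughout.

- **Collision.** If two drawn arcs overlap on the circle, report failure.
- **Visible disagreement.** Suppose that $Q$ is one of the $R_p$ or a recorded arc, and that $|v_i(Q)-v_1(Q)|>\zeta$ for some $i$. Then $d(1,i)>kN^{-30}$. By (2), the original task with any ideal solution is an outcome of type 2. Return it.

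We may therefore assume below that all drawn arcs are disjoint, and that
$$|v_i(Q)-v_1(Q)|\le\zeta\quad\text{whenever $Q$ is some $R_p$ or a recorded arc.}\tag{7}$$

**Step 1: measure the fluctuation.** Choose $a$ uniformly from $(0,c)$, and put $h=\lceil6\ln(400k)\rceil$. Draw and record $2h/\beta=800kh$ arcs of length $a$. Let $\mathrm{lo}_i$ and $\mathrm{hi}_i$ be the $h$-th smallest and $h$-th largest of their values to agent $i$. Put
$$\Delta=\max_i(\mathrm{hi}_i-\mathrm{lo}_i),$$
and let $r$ be an agent attaining the maximum. By (7), $\Delta\le2\zeta$.

Draw and record one arc $Q$ of length $8c$. Put $s_i=v_i(Q)/(8c)$, and rescale the valuations to $u_i=v_i/s_i$. Then $u_1=v_1$ and $|s_i-1|\le N^{-13}/8$. Hence
$$|u_i(S)-v_i(S)|\le N^{-13}\qquad\text{for every piece } S\subseteq R.\tag{8}$$

For $m\in[0,8c]$, to **pay $m$** means to draw and record arcs of length $m$ until one of them, $P$, satisfies
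$$|u_i(P)-m|\le N\Delta\qquad\text{for all } i .$$
If $h$ tries are not enough, report failure.

**Step 2: create a gap at scale $\Delta$.** Skip this step if $\Delta=0$.

Pay $\lambda=N^{10}\Delta\le c$, and call the resulting arc $R'$. It will be the new pool. Both $u_i(R')$ and $v_i(R')$ lie in $[\lambda/2,2\lambda]$. Define
$$v_i'=v_i/v_i(R')=u_i/u_i(R').$$
A difference of $b\Delta\ge0$ in $u_i$ is thus a difference between $\frac12bN^{-10}$ and $2bN^{-10}$ in $v_i'$.

We construct disjoint *tokens* $T_1,\dots,T_k$ with the following property:

> **(T)** Each token is a union of at most two recorded arcs of total length at most $4c$. The matrix $v_i'(T_p)$ has an equilibrium with gap $N^{-12}$ whose payments lie in an interval of length $N^{-3}$.

Draw $64000k^2$ arcs of length $a$, and have **only agent $r$** evaluate them. Keep $2k$ *high* arcs, which she values at least $\mathrm{hi}_r$, and $2k$ *low* arcs, which she values at most $\mathrm{lo}_r$. If there are not enough, report failure.

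Record the $4k$ kept arcs. Apply Lemma 5 to each of the two families, with
$$w_{ip}=u_i(\text{arc }p)-a,\qquad\Lambda=N^4\Delta .$$

*Case A: one family gives alternative (a).* Regard its equilibrium as one for the values $u_i(\text{arc }p)$. By (7) and (8), all these values are within $2N^{-13}$ of $a$. So the payments differ by at most $4N^{-13}$. Shift them so that agent 1's payment is zero, which makes $t_1=a$.

Apply Lemma 4 with $\Gamma=\Lambda$. For the second equilibrium use $k$ empty pieces with zero payments. We obtain an equilibrium with gap $\Lambda/(2k)$, and $|\theta-a|\le\Lambda\le 2N^{-16}$.

Add $c$ to all its payments, which then lie in $[0,3c]$. Pay each of them. Let $T_j$ be the union of agent $j$'s item and its payment arc.

Under $u_i$, the envy among the tokens is at most $2N\Delta$. The advantage across the two sides is at least $\Lambda/(2k)-2N\Delta\ge N^3\Delta$. Under $v_i'$, these bounds become $4N^{-9}$ and $\frac12N^{-7}$. Lemma 3 gives payments in $[0,N^{-8}]$ and gap at least $\frac12N^{-7}-N^{-8}$. This proves (T).

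*Case B: both families give alternative (b).* We have $k$ high arcs that can be assigned with envy at most $2\Lambda$ under $u_i$, and hence at most $4N^{-6}$ under $v_i'$. Lemma 3 gives an equilibrium for $v'$ on these arcs, with payments in $[0,N^{-5}]$ and utilities $t^H$. In the same way we obtain one on $k$ low arcs, with utilities $t^L$.

Agent 1 values all these arcs equally, so $|t_1^H-t_1^L|\le N^{-5}$. By (1),
$$(t_r^H-t_1^H)-(t_r^L-t_1^L)\ \ge\ \frac{\mathrm{hi}_r-\mathrm{lo}_r}{v_r(R')}\ \ge\ \tfrac12N^{-10}.$$
Apply Lemma 4 with $\Gamma=\frac12N^{-10}$, and take the kept arcs as tokens. The gap is $N^{-10}/(4k)\ge N^{-12}$. Since $|\theta|\le2N^{-5}$, the payments lie in an interval of length $3N^{-5}$. This proves (T).

**Step 3: allocate everything else.** Let $S$ be $R_1$ with $R'$ and the tokens removed. If $\Delta=0$, let $S=R_1$. The removed length $\omega=v_1(R_1\setminus S)$ is at most $5kc$. Define pieces and provisional payments by
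$$A_p=B_p\cup R_p,\qquad b_p=6c-\omega/k\in[c,6c]\qquad(p\ne1),$$
$$A_1=B_1\cup S,\qquad b_1=-\sum_{p\ne1}b_p .$$
Then $v_1(A_p\setminus B_p)+b_p=(1-\omega)/k$ for every $p$. By (7) and (8),
$$|u_i(A_p\setminus B_p)-v_1(A_p\setminus B_p)|\le(2k+2)\zeta+N^{-13}\le N^{-12}.$$

The task is ready, so the matrix $u_i(A_p)+b_p$ satisfies the hypothesis of Lemma 3 with $e=3N^{-9}$. Shift the resulting payments to sum to zero, and add them to the $b_p$. This gives an equilibrium $(\pi,y)$ for the matrix $u_i(A_p)$ with
$$\sum_py_p=0,\qquad |y_p-b_p|\le3kN^{-9}\le c .$$
In particular, $y_p\in[0,7c]$ for $p\ne1$.

For each $p\ne1$, pay $y_p$. The payment arc lies in $S$, because there are no collisions. Move it from $A_1$ to $A_p$. The resulting pieces $A_p'$, including $A_1'$, satisfy
$$|u_i(A_p')-u_i(A_p)-y_p|\le kN\Delta .$$
So under $\pi$ the envy among the $A'_p$ is at most $2kN\Delta\le N^2\Delta$ in the units $u_i$.

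If $\Delta=0$, the entire pool has been allocated with no envy. Return this solution.

If $\Delta>0$, the envy under $v_i'$ is at most $2N^{-8}$. Lemma 3 gives an equilibrium for $v_i'(A_p')$ with payments in $[0,N^{-7}]$. Give each agent the union of her item in this equilibrium and her token in the equilibrium of (T), and add her two payments.

Slacks add, so the result is an equilibrium with gap $N^{-12}$. Its payments lie in an interval of length $2N^{-3}\le1/(2k)$. After a shift, it is an ideal solution of the task with these bundles and pool $R'$. The gap implies $\kappa(N^{-30})\ge2$.

Each new bundle consists of one old bundle and part of $R$, and the rest of $R$ is exactly $R'$. Hence every solution of the new task solves the old one. Return this outcome of type 2.

All these deductions use only values that the procedure has observed. So every returned outcome is correct, whatever the random choices were.

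### 4.3 Cost and success probability

The procedure makes at most $2k$ payments. It therefore records $O(kh)$ arcs, at $O(k)$ queries each. The other $O(k^2)$ arcs cost $O(1)$ queries each. The total is $O(k^2\log k)$.

Call $a$ *good* if the set $\{a'\in(0,c):D(a')>D(a)\}$ has measure at most $c/5$. Let $z$ be the least number with $\Pr[D(a)>z]\le1/5$. Then $\Pr[D(a)\ge z]\ge1/5$, and every $a$ with $D(a)\ge z$ is good. So $a$ is good with probability at least $1/5$.

Fix a good $a$, and let $s^*$ be given by Lemma 9 with $\sigma=D(a)$. We bound the probabilities of five bad events.

**(i) Inaccurate order statistics.** We want, for every $i$,
$$\mathrm{lo}_i\le q_i^-(a)\qquad\text{and}\qquad\Pr[Z_{a,i}\le\mathrm{lo}_i]\ge\beta/4,$$
where the probability is over a fresh arc. We also want the two symmetric statements for $\mathrm{hi}_i$.

The number of samples at most $q_i^-(a)$ has mean at least $2h$. By a Chernoff bound, the first statement fails with probability at most $e^{-h/4}$.

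The half-line $\{z:\Pr[Z_{a,i}\le z]<\beta/4\}$ has probability at most $\beta/4$. So the number of samples in it has mean at most $h/2$. The second statement fails only if this number is at least $h$, which has probability at most $e^{-h/6}$.

Altogether this event has probability at most $4ke^{-h/6}\le0.01$. Outside it, $\Delta\ge D(a)$.

**(ii) An inaccurate slope.** By Lemma 9, $\|8cs-8cs^*\|>320D(a)$ with probability at most $0.16$.

**(iii) A failed payment.** Suppose neither (i) nor (ii) occurs. For every $m\in[0,8c]$, a fresh arc satisfies $\|Z_m-ms\|\le640\Delta$ with probability at least $0.84$, and such an arc is accepted. Each amount is fixed before its arcs are drawn. So some payment fails with probability at most $2k(0.16)^h\le0.01$.

**(iv) Too few high or low arcs.** Outside (i), each of the two counts has mean at least $64000k^2\beta/4=40k$. One of them is below $2k$ with probability at most $2e^{-5k}\le0.01$.

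**(v) A collision.** At most $N^2$ arcs are drawn, each of length at most $8c$. A fresh arc meets a given earlier arc with probability at most $16c/L\le16ck$. So a collision has probability at most $8N^4ck\le0.01$.

If none of these events occurs, the procedure succeeds. Stopping early on a visible disagreement is also a success. The success probability is therefore at least $\frac15(1-0.2)>\frac1{10}$. This proves Proposition 8. ∎

## 5. Proofs of the theorems

**Proof of Theorem 2.** The input is a task with an ideal solution. Apply Proposition 7 to obtain ready tasks. Solve each ready task as follows.

1. If it has one agent, give her the bundle and the pool.
2. Otherwise repeat Proposition 8 until it succeeds, forgetting the points recorded in failed attempts.
3. If the outcome is a solution, return it. Otherwise apply Proposition 7, which produces at least two ready tasks, and solve these recursively.

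By the two propositions, the output is a solution of the original task. So it is complete and envy-free, cuts no $B_j$, and gives each agent $i$ at least $v_i(B_i)$.

The groups of the ready tasks are distinct nonempty sets, any two of which are nested or disjoint. There are thus fewer than $2n$ of them, and fewer than $n$ have at least two agents.

The numbers $g$ over all calls to Proposition 7 therefore sum to less than $2n$. On every run, these calls cost $O(n^3\log^2n)$ queries in total.

Fewer than $n$ successful attempts are needed. Conditional on the past, each attempt succeeds with probability at least $1/10$. So the expected number of attempts is at most $10n$. By a Chernoff bound, the number exceeds $100n$ with probability at most $e^{-n}$. Each attempt costs $O(n^2\log n)$ queries, which proves both query bounds. ∎

**Proof of Theorem 1 for cake.** Agents who value the whole cake at zero can be given nothing. If all agents do, any complete allocation works. For the remaining agents, apply Theorem 2 with empty bundles.

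The calls to Proposition 7 record $O(n^2\log^2n)$ points in total, and the successful attempts record $O(n^2\log n)$. This bounds the number of intervals. ∎

**Proof of Theorem 1 for chores.** If some agent has total cost zero, give her everything. Otherwise read the $v_i$ as costs and the payments as amounts of chore. Reverse the preference inequalities in the definitions of envy, readiness, equilibrium and slack. In particular, $t_i=\min_p(w_{ip}+y_p)$.

Negating values and payments shows that Lemmas 3–5 hold with the preference inequalities reversed. In Lemma 3, shift the payments back into $[0,ke]$. Inequality (1) is unchanged.

Lemma 6 and Lemma 9 do not involve preferences. The rest of Section 4 uses only Lemmas 3–5, inequality (1) and two-sided error bounds. So Proposition 8 carries over as written.

In Proposition 7, replace $f_j$ by $-f_j$. Then (4) and (5) hold with their left sides negated. In a solution of her new task, agent $i$ bears cost at most $v_i(B_i')+\rho+\varepsilon$, because she does not envy the holder of $B_i'$. By the reversed form of (5), this is at most her cost for any bundle of another group. So Proposition 7 also carries over, and the recursion and its analysis are the same. ∎
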